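\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dd}{\hbox{-}}
\newcommand{\cc}{\hbox{-}\cdots\hbox{-}}
\newcommand{\len}[1]{\|#1\|}
\newcommand{\claim}[2]{\par\medskip\noindent\textbf{(#1)} \emph{#2}\par\smallskip}

\title{Finding an odd hole and recognizing perfect graphs\\ in $O(n^5\log^2 n)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that, for a graph with $n$ vertices and $m$ edges, finds an odd hole or determines that there is none in time $O(mn^3\log^2 n)$. Consequently perfect graphs can be recognized in time $O(n^5\log^2 n)$. The best previous bounds were $O(mn^5)$ and $O(n^7)$. The algorithm does not use fast matrix multiplication.
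\end{abstract}

\section{Introduction}

Graphs are finite and simple. The input graph $G$ has $n$ vertices and $m\ge1$ edges. A \emph{hole} is an induced cycle of length at least four, and it is \emph{odd} if its length is odd. By the strong perfect graph theorem~\cite{SPGT}, a graph is perfect if and only if neither it nor its complement has an odd hole.

Chudnovsky, Cornu\'ejols, Liu, Seymour and Vu\v{s}kovi\'c~\cite{CCLSV} showed how to recognize perfect graphs in time $O(n^9)$. Chudnovsky, Scott, Seymour and Spirkl~\cite{CSSS} gave the first polynomial-time test for odd holes, also with running time $O(n^9)$. Lai, Lu and Thorup~\cite{LLT} improved this to $O(m^2n^4)$. The best previous bound that we know of is $O(mn^5)$, due to Chiu, Lai and Lu~\cite{CLL}; it gives $O(n^7)$ for perfect graphs. We improve both of their bounds by a factor of $n^2/\log^2n$.

\begin{theorem}\label{main}
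There is a deterministic algorithm that, in time $O(mn^3\log^2n)$, outputs an odd hole of $G$ or determines that $G$ has none.
\end{theorem}

Applying this to $G$ and its complement gives the following.

\begin{corollary}
In time $O(n^5\log^2n)$ one can decide whether $G$ is perfect, and if it is not, output an odd hole of $G$ or of its complement.
\end{corollary}

The bound in Theorem~\ref{main} equals that of the pyramid test of~\cite{LLT}, which is our first step. All the other steps take time $O(mn^3)$.

\paragraph{Method.}
The earlier algorithms guess at least five vertices in order to ``clean'' a shortest odd hole and reconstruct it. We mainly look for a different certificate, which we call a frame, and we guess only three vertices. There are three new ingredients:
\begin{itemize}
\item an $O(mn^3)$ test for jewels in graphs with no pyramid or $5$-hole (Section~\ref{sec:jewel});
\item a proof that three vertices suffice to clean a shortest frame (Section~\ref{sec:clean});
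\item a proof that, after cleaning, a single breadth-first search from one of these three vertices exposes a frame or an odd hole (Sections~\ref{sec:short} and~\ref{sec:alg}).
\end{itemize}
The configuration that we call a frame is mentioned in the introduction of~\cite{CSSS}, in a description of an earlier version of that paper. The inclusion--exclusion argument in Section~\ref{sec:clean} comes from the proof of the Roussel--Rubio lemma (see~\cite{RR,SPGT}), and our use of $5$-holes there is modelled on the heavy edge theorem of~\cite{CSSS}. Step~2 of the algorithm is a version of the known test for heavy-cleanable holes~\cite{CSSS,LLT}. The proof of Theorem~\ref{main} uses only two outside results, Theorems~\ref{tree} and~\ref{geodesic} below.

\section{Preliminaries}

Throughout, \emph{path} means induced path. The length of a path $P$ is $\len P$, and its interior is $P^*$. We write $u\dd A\dd v$ for a path from $u$ to $v$ with interior in $A$. We write $u\sim v$ if $u,v$ are adjacent. For $X\subseteq V(G)$, let $N(X)$ be the set of vertices outside $X$ with a neighbour in $X$, and let $N[X]=X\cup N(X)$. Two disjoint sets are \emph{complete} to each other if all edges between them are present, and \emph{anticomplete} if none is.

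A \emph{pyramid} consists of a triangle and three paths from its three vertices to a vertex outside it, the \emph{apex}. The paths are disjoint except for the apex, at least two of them have length at least two, and their vertices span no edges other than those of the paths and the triangle. Two of the paths have the same parity, and these two induce an odd hole. We specify a pyramid by listing its three paths, each from the triangle to the apex. We often use the following special case.
\begin{itemize}
\item[(P)] If a vertex outside a hole has exactly three neighbours in the hole, and exactly one pair of them is adjacent, then there is a pyramid.
\end{itemize}

A \emph{frame} is a triple $(F,P,x)$ such that
\begin{itemize}
\item $P$ is a path of odd length at least three, and $x\notin V(P)$ is adjacent to both its ends;
\item $F$ is a connected set of vertices, anticomplete to $P^*\cup\{x\}$, and both ends of $P$ lie in $N(F)$.
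\end{itemize}
We call $F$ the \emph{base}, $x$ the \emph{hub}, and $\len P$ the \emph{length} of the frame. The hub may have neighbours in $P^*$. Let $D$ be a path between the ends of $P$ with interior in $F$. Then $V(D)\cup V(P)$ and $V(D)\cup\{x\}$ induce holes of different parity. So from a frame we obtain an odd hole in time $O(n^2)$.

A \emph{jewel} is a frame of length three. A graph is \emph{reduced} if it has no pyramid, jewel or $5$-hole. Such a graph has no pyramid or jewel in the sense of~\cite{CCLSV,CSSS}.

Let $C$ be a shortest odd hole. A vertex is \emph{$C$-major} if its neighbours in $C$ are not contained in a three-vertex path of $C$. The hole $C$ is \emph{clean} if no vertex is $C$-major.

\begin{theorem}[{\cite[Theorem 1.1]{LLT}}]\label{tree}
Given three vertices of a graph with $n$ vertices, one can decide in time $O(n^2\log^2n)$ whether some induced tree contains all three.
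\end{theorem}

\begin{theorem}[{\cite[Theorem 4.1]{CCLSV}}]\label{geodesic}
Let $C$ be a clean shortest odd hole in a reduced graph. Let $u,v\in V(C)$ be distinct and nonadjacent, and let $L_1,L_2$ be the two paths of $C$ between them, where $\len{L_1}<\len{L_2}$. Then $L_1$ is a shortest path between $u,v$. Moreover, for every shortest path $Q$ between $u,v$, the union $Q\cup L_2$ is a shortest odd hole.
\end{theorem}

The next lemma is \cite[Theorem 1.3]{LLT}. We recall the reduction to show that the pyramid can also be output.

\begin{lemma}\label{pyramid}
In time $O(mn^3\log^2n)$ one can find a pyramid or determine that there is none.
\end{lemma}

\begin{proof}
For each of the $O(mn)$ triangles $\{b_1,b_2,b_3\}$, delete all other vertices with at least two neighbours in the triangle, delete the edges of the triangle, and make the remaining neighbourhood of each $b_i$ a clique. A pyramid on this triangle becomes an induced tree containing $b_1,b_2,b_3$. Conversely, such a tree contains exactly one neighbour of each $b_i$, and so uses no added edge. If the tree is minimal, its vertex set therefore induces a pyramid in $G$. Apply Theorem~\ref{tree} for each triangle. After the first success, $n$ further calls find a minimal tree by deleting vertices one at a time.
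\end{proof}

\section{Finding a jewel}\label{sec:jewel}

\begin{theorem}\label{jewel}
If $G$ has no pyramid or $5$-hole, then in time $O(mn^3)$ one can find a jewel or determine that there is none.
\end{theorem}

\begin{proof}
For an ordered triangle $(x,u,a)$, put
\[
H=N(a)\setminus N[\{x,u\}],\qquad B_1=N(x)\setminus N[\{a,u\}],\qquad B_2=(N(x)\cap N(u))\setminus N[a].
\]
For $b\in B_1$, a \emph{route} for $(x,u,a,b)$ is a path from $a$ to $b$ whose interior is disjoint from $N[\{x,u\}]$. For each component $K$ of $G-N[\{x,u,a\}]$ with a neighbour in $H$, and for $i=1,2$, let $h_i(K)$ be a vertex of $H\cap N(K)$ with the fewest neighbours in $B_i$. For every $b\in B_1$ we record at most three vertices:
\begin{itemize}
\item the second vertex of a shortest route, if there is a route;
\item for $i=1,2$, one vertex $h_i(K)$ such that $b\in N(K)$ and $h_i(K)\not\sim b$, if there is one.
\end{itemize}
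A vertex recorded by the second rule is the second vertex of a route of length at least three. One breadth-first search from $a$ handles the first rule for all $b$. So all this takes time $O(n^2)$ per triangle.

Next, for each ordered triangle $(x,u,v)$, compute the components of $G-N[\{x,u,v\}]$ and their neighbourhoods. For every pair $a,b\in N(x)$ such that $a\dd u\dd v\dd b$ is a path, test whether some vertex recorded for $(x,u,a,b)$ lies in a component that contains a neighbour of $b$. If so, that component is the base of a jewel with path $a\dd u\dd v\dd b$ and hub $x$. This also takes time $O(n^2)$ per triangle, so the total time is $O(mn^3)$.

Suppose that $G$ has a jewel but none is found. Choose a jewel, with path $a\dd u\dd v\dd b$ and hub $x$, and a path $D$ from $a$ to $b$ through its base, with $\len D$ minimum over all jewels. Let $C$ and $C_x$ be the holes induced on $V(D)\cup\{u,v\}$ and $V(D)\cup\{x\}$. Since there is no $5$-hole, $\len D\ge4$ and $x$ has a neighbour in $\{u,v\}$. By (P), $x$ is adjacent to both. Let $h$ and $g$ be the neighbours in $D$ of $a$ and $b$ respectively. There is a symmetry exchanging $(a,u,h)$ with $(b,v,g)$.

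\claim{1}{If $w\in N(v)\setminus N[\{x,u\}]$ has a neighbour in $V(D)$, then $w\sim b$.}

Suppose $w\not\sim b$. Let $d,d'$ be the first and last neighbours of $w$ on $D$, starting from $a$. If $d\sim d'$, then (P) applies to $w$ and $C$. If $d=d'$, then $x\dd a\cc d$, $v\dd w\dd d$, $b\cc d$ is a pyramid, where the dots follow $D$. Otherwise $x\dd a\cc d\dd w$, $v\dd w$, $b\cc d'\dd w$ is a pyramid. This proves (1).

\medskip
A route $Q$ for $(x,u,a,b)$ \emph{fails} if its second vertex is not in a component of $G-N[\{x,u,v\}]$ containing a neighbour of $b$. In that case $v$ has a neighbour in $Q^*$. Let $y$ be the first one, and let $A$ be the set of vertices of $Q^*$ before $y$. Since $Q$ fails, $A$ is anticomplete to $D^*\cup\{b\}$. It is also anticomplete to $\{x,u,v\}$, and it is empty exactly when $y\sim a$.

\claim{2}{$y\sim b$, and $y$ has a neighbour in each of $D^*\setminus\{h\}$ and $D^*\setminus\{g\}$.}

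If $y$ has no neighbour in $V(D)$, then $x\dd a$, $v\dd y\dd A\dd a$, $b\dd D^*\dd a$ is a pyramid. So $y\sim b$ by (1). Suppose that $N(y)\cap D^*$ is $\emptyset$, $\{h\}$ or $\{g\}$. If $y\sim a$, then (P) applies to $y$ and $C$ in the first case, and to $y$ and $C_x$ in the other two. So $y\not\sim a$. In the first case $y\dd A\dd a$, $v\dd u\dd a$, $b\dd D^*\dd a$ is a pyramid. In the second, (P) applies to $y$ and $C$. In the third, $y\dd A\dd a$, $b\dd x\dd a$, $g\dd D^*\dd a$ is a pyramid. This proves (2).

\claim{3}{Let $Q$ and $Q'$ be failing routes for $(x,u,a,b)$ and $(x,v,b,a)$, with last interior vertices $y$ and $y'$. If one of them has length at most $\len D$, then $y\sim y'$ and both have length two.}

By (2), $y$ is the vertex defined above. Symmetrically, $y'$ is adjacent to $u,a$ and not to $x,v$. We may assume $\len Q\le\len D$. Suppose $y\not\sim y'$. By (2) there is a path $R$ from $y'$ to $y$ with interior in $D^*\setminus\{h\}$. Write $Q=a\dd f_1\cc f_s\dd y\dd b$, so $A=\{f_1,\dots,f_s\}$.

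If $y'$ has no neighbour in $A$, then $a\dd A\dd y$, $u\dd v\dd y$, $R$ is a pyramid. So let $f_i$ be its last neighbour in $A$. If $i=1$, then $a\dd x\dd v\dd y$, $f_1\cc f_s\dd y$, $R$ is a pyramid. If $i\ge2$, there is a jewel with path $y'\dd a\dd x\dd v$, hub $u$ and base $\{f_i,\dots,f_s,y\}$. The path through this base has length $s-i+3<\len Q\le\len D$, contrary to the choice of $D$.

Thus $y\sim y'$. Since neither $x\dd u\dd y'\dd y\dd b\dd x$ nor $x\dd v\dd y\dd y'\dd a\dd x$ is a $5$-hole, we have $y'\sim b$ and $y\sim a$. This proves (3).

\medskip
The shortest routes chosen for $(x,u,a,b)$ and $(x,v,b,a)$ both fail, and have length at most $\len D$. By (3), the second is $b\dd y'\dd a$ for some $y'$, and every failing route for $(x,u,a,b)$ has length two. Hence the second rule recorded nothing for $(x,u,a,b)$.

Let $K$ be the component of $G-N[\{x,u,a\}]$ containing $D^*\setminus\{h\}$, and put $y_i=h_i(K)$ for $i=1,2$. Then $y_i\sim b$. Also $y_i\sim v$, since $a\dd u\dd v\dd b\dd y_i\dd a$ is not a $5$-hole. So $a\dd y_i\dd b$ is a failing route, and $y_i\sim y'$ by (3).

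Now $h\in H\cap N(K)$. The vertices $b\in B_1$ and $v\in B_2$ are adjacent to $y_1,y_2$ and not to $h$. By the choice of $y_i$, there is therefore $b_i\in B_i$ adjacent to $h$ and not to $y_i$. We deduce the following nonadjacencies in turn. In each case, adjacency would give the $5$-hole shown.
\[
\begin{array}{ll@{\qquad\qquad}ll}
\text{(i) } b_1\not\sim v: & a\dd u\dd v\dd b_1\dd h\dd a; &
\text{(ii) } b_1\not\sim y': & y'\dd b_1\dd x\dd v\dd y_1\dd y';\\
\text{(iii) } b_1\not\sim y_2: & b_1\dd y_2\dd y'\dd u\dd x\dd b_1; &
\text{(iv) } h\not\sim y_2: & x\dd v\dd y_2\dd h\dd b_1\dd x;\\
\text{(v) } b_2\not\sim v: & a\dd h\dd b_2\dd v\dd y_2\dd a; &
\text{(vi) } b_2\not\sim b: & a\dd h\dd b_2\dd b\dd y_2\dd a;\\
\text{(vii) } b_2\not\sim y': & y'\dd b_2\dd x\dd v\dd y_2\dd y'.
\end{array}
\]
By (v) and (vi), there is a jewel with path $b_2\dd u\dd v\dd b$, hub $x$ and base $D^*$. The path through its base is no longer than $D$, so this jewel is also a minimum one. Apply (1) to it, with its path reversed and $w=y'$. Since $y'\sim b$, we get $y'\sim b_2$, contrary to (vii).
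\end{proof}

\section{A parity lemma}\label{sec:parity}

In Sections~\ref{sec:parity}--\ref{sec:short} we make the following assumption.
\begin{itemize}
\item[(A)] $G$ is reduced and has a frame. The minimum length of a frame is $k$, and every odd hole of $G$ has length at least $k+4$.
\end{itemize}
Thus $k$ is odd and $k\ge5$. We fix the path $P=p_0\dd p_1\cc p_k$ of a frame of length $k$, and write $P[i,j]=p_i\cc p_j$. A \emph{base of $P$} is a set $F$ such that $(F,P,x)$ is a frame for some $x$.

\begin{lemma}\label{parity}
Let $Q_1,Q_2$ be paths of different parity between nonadjacent vertices $u,v$, and let $X=V(Q_1)\cup V(Q_2)$. Suppose that $G[X]$ has no odd hole, and that some path $D$ between $u,v$ has $D^*$ anticomplete to $X\setminus\{u,v\}$. Then $G[X]$ contains a path $Q$ between $u,v$ with $\len Q\le\max(\len{Q_1},\len{Q_2})$, and a vertex $w\notin V(Q)$, such that the subpath of $Q$ between the first and last neighbours of $w$ has odd length at least $k$.
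\end{lemma}

\begin{proof}
Among the paths of $G[X]$ between $u,v$ whose parity differs from that of the distance between $u,v$ in $G[X]$, let $Q$ be shortest. It is no longer than one of $Q_1,Q_2$. Form $G'$ from $G[X]$ by adding a new path $D'$ between $u,v$, of length more than $|X|+5$, such that $Q\cup D'$ is an odd hole.

The graph $G'$ is reduced. Indeed, the new vertices have degree two and lie on no cycle of length at most five. A pyramid that uses a new vertex has all of $D'$ within one of its three paths, and replacing $D'$ by $D$ gives a pyramid of $G$. In a jewel, the path and hub form a $5$-cycle, so they use no new vertex. If a path through the base uses $D'$, the same replacement gives a jewel of $G$.

Every odd hole of $G'$ contains $D'$, so $Q\cup D'$ is a shortest odd hole. Since $Q$ is not a shortest path, Theorem~\ref{geodesic} shows that this hole is not clean. So for some $w\in X\setminus V(Q)$, the subpath $R$ of $Q$ between the first and last neighbours of $w$ has length at least three. If $R$ were even, replacing $R^*$ by $w$ would contradict the choice of $Q$. So $R$ is odd. It is the path of a frame in $G$ with hub $w$ and base $V(Q\cup D)\setminus V(R)$. Hence $\len R\ge k$.
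\end{proof}

\begin{corollary}\label{sameparity}
Let $F$ be a connected set and let $u,v\in N(F)$ be nonadjacent. Let $Q_1,Q_2$ be paths between $u,v$ of length at most $k$, with interiors anticomplete to $F$, such that $X=V(Q_1)\cup V(Q_2)$ contains no odd hole. Suppose that both have length less than $k$, or that $u,v$ have no common neighbour in $X$. Then $Q_1,Q_2$ have the same parity.
\end{corollary}

\begin{proof}
Otherwise Lemma~\ref{parity} applies with $D=u\dd F\dd v$. Then $\len Q=k$ and $w$ is adjacent to $u$ and $v$, a contradiction.
\end{proof}

\section{Cleaning with three vertices}\label{sec:clean}

For a base $F$ of $P$, let
\[
Z(F)=(N(p_0)\cap N(p_k))\setminus N[F].
\]
This is the nonempty set of possible hubs. Let $Y(F)$ be the set of vertices in $N(F)$ that have a neighbour in $P^*$ and a nonneighbour in $Z(F)$. Both sets are disjoint from $V(P)$.

\begin{theorem}\label{structure}
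Let $F$ be a base of $P$, and suppose that some vertex of $Y(F)$ is nonadjacent to $p_0$. Then every such vertex is anticomplete to $Z(F)$, and some vertex of $P^*$ is complete to $Y(F)\cup Z(F)$.
\end{theorem}

\begin{proof}
Write $Y=Y(F)$ and $Z=Z(F)$. Whenever we use Corollary~\ref{sameparity} in this proof, the two paths have at most $k+3$ vertices in total, so by (A) they contain no odd hole.

For $w\notin V(P)$, a \emph{$w$-gap} is a subpath of $P$ of length at least two whose ends are adjacent to $w$ and whose other vertices are not. By (A), every $w$-gap is even. Let $E(w)$ be the set of edges of $P$ with both ends adjacent to $w$. For $z\in Z$, the number $|E(z)|$ is odd. So $z$ has at least four neighbours in $P$, by (P) applied to a hole formed by $P$ and a path through $F$. A \emph{link} between nonadjacent vertices $w,w'\notin V(P)$ is a path between them with interior in $V(P)$.

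\claim{1}{Let $y\in Y$ and $z\in Z$ be nonadjacent. Then there is an edge in $E(z)$ such that $y$ is adjacent to each of its ends that lies in $P^*$. In particular, $y,z$ have a common neighbour in $P^*$.}

Call a $z$-gap \emph{touched} if $y$ has a neighbour in its interior. Mark $p_0$, $p_k$, the common neighbours of $y,z$ in $P$, and the ends of all touched gaps. Some vertex of $P^*$ is marked, since $y$ has a neighbour in $P^*$ and $P$ is not a $z$-gap.

Let $F'$ consist of $F$, $y$, and the interiors of the touched gaps. It is connected and anticomplete to $z$, and every marked vertex is adjacent to $z$ and lies in $N(F')$. Suppose the subpath between two consecutive marked vertices has odd length at least three. It is not a touched gap, so its interior is anticomplete to $F'$. This gives a frame with base $F'$ and hub $z$ of length less than $k$, which is impossible. Since $k$ is odd, some two marked vertices $u,v$ are adjacent.

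Suppose that $uv$ is not as required, say $u\in P^*$ and $y\not\sim u$. Then $u$ is an end of a touched gap $J$, and $v\notin V(J)$. Let $u'$ be the other end of $J$. Since $z$ has at least four neighbours in $P$, not both $u',v$ are ends of $P$. Since $v$ is marked, there is a path $Q$ from $v$ to $y$ whose interior is empty, or lies in the interior of a touched gap with end $v$, or lies in $F$; we use the last option only if $v$ is an end of $P$. In each case $Q^*$ is anticomplete to $V(J)\cup\{z\}$.

Let $w,w'$ be the neighbours of $y$ in $J$ closest to $u,u'$ respectively. If $w=w'$, then $u\cc w$, $z\dd u'\cc w$, $v\dd Q^*\dd y\dd w$ is a pyramid. If $w,w'$ are distinct and nonadjacent, then $u\cc w\dd y$, $z\dd u'\cc w'\dd y$, $Q$ is a pyramid. So $w\sim w'$.

Suppose $V(J)\subseteq P^*$. Since $J$ is even, $J\ne P[1,k-1]$, so some end $p$ of $P$ has no neighbour in $J$. Then $w\cc u\dd z$, $w'\cc u'\dd z$, $y\dd F\dd p\dd z$ is a pyramid. So by symmetry we may assume $u'=p_0$. If $w'\ne p_0$, then $w\cc u\dd z\dd p_0$, $w'\cc p_0$, $y\dd F\dd p_0$ is a pyramid. Thus the neighbours of $y$ in $J$ are $p_0$ and $p_1$.

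Let $u=p_j$. Then $j$ is even and $v=p_{j+1}\ne p_k$, so $2\le j\le k-3$. The hole $p_0\dd z\dd v\dd Q^*\dd y\dd p_0$ is even by (A), so $Q$ is odd. The neighbour of $y$ in $Q$ is $p_{j+\len Q}\in P^*$, and its index is odd, so $j+\len Q\le k-2$. Also $y\not\sim p_k$, since otherwise $y\dd p_1\cc p_j\dd z\dd p_k\dd y$ is an odd hole of length at most $k$. Now
\[
y\dd p_1\cc p_j\dd z\dd p_k\qquad\text{and}\qquad y\dd Q^*\dd v\dd z\dd p_k
\]
are paths of different parity and of length less than $k$, contrary to Corollary~\ref{sameparity}. This proves (1).

\claim{2}{If $y\in Y$ is adjacent to neither $p_0$ nor $p_1$, then $y$ is anticomplete to $Z$, and its first neighbour in $P$ has even index.}

Let $z\in Z$ be nonadjacent to $y$. By (1), $y,z$ have a common neighbour $u$ in $P[2,k-1]$, and $p_0\dd z\dd u\dd y$ is a path. A neighbour of $y$ in $Z$ would be the hub of a jewel with this path and base $F$. If the first neighbour $p_i$ of $y$ had odd index, then $i\le k-2$, and the path $p_0\cc p_i\dd y$ would be even, contrary to Corollary~\ref{sameparity}. This proves (2).

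\claim{3}{If $y\in Y$ is adjacent to $p_1$ and not to $p_0$, then $y$ is anticomplete to $Z$, and $p_1$ is complete to $Y\cup Z$.}

Let $z\in Z$ be any nonneighbour of $y$. If $y,z$ had a common neighbour $u$ in $P[2,k-1]$, there would be a jewel with path $p_0\dd z\dd u\dd y$, hub $p_1$ and base $F$. So $z\sim p_1$ by (1). Since $z$ has at least four neighbours in $P$, and the odd path $P[1,k-1]$ is not a $z$-gap, $z$ has a neighbour in $P[2,k-2]$. Similarly $P[1,k-1]$ is not a $y$-gap. Hence either
\begin{itemize}
\item[(a)] $y$ has no neighbour in $P[2,k-1]$, or
\item[(b)] there is a link $R$ from $y$ to $z$ with interior in $P[2,k-2]$.
\end{itemize}

Suppose $y\sim p_k$. Take a shortest path $p_0\cc f$ in $G[F\cup\{p_0\}]$ from $p_0$ to a vertex $f$ adjacent to $y$ or $p_k$. If $f\not\sim y$, then $z\dd p_k$, $p_1\dd y\dd p_k$, $p_0\cc f\dd p_k$ is a pyramid. If $f\not\sim p_k$, then $z\dd p_k\dd y$, $p_1\dd y$, $p_0\cc f\dd y$ is a pyramid. So $\{f,y,p_k\}$ is a triangle. In case (a), $f\cc p_0\dd p_1$, $y\dd p_1$, $p_k\dd p_{k-1}\cc p_1$ is a pyramid. In case (b), $f\cc p_0\dd z$, $R$, $p_k\dd z$ is a pyramid.

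Thus $y\not\sim p_k$, and $y\dd p_1\dd z\dd p_k$ is a path. A neighbour of $y$ in $Z$ would be the hub of a jewel with this path. So $y$ is anticomplete to $Z$. As $z$ was an arbitrary nonneighbour of $y$, it follows that $p_1$ is complete to $Z$.

In case (b), the paths $y\dd R^*\dd z\dd p_0$ and $y\dd R^*\dd z\dd p_k$ have the same length, which is less than $k$. By Corollary~\ref{sameparity}, the first has the parity of $y\dd p_1\dd p_0$ and the second has the parity of $y\dd p_1\dd z\dd p_k$. This is impossible, so (a) holds.

Suppose $w\in Y$ is nonadjacent to $p_1$, and let $z'\in Z$ be nonadjacent to $w$. The edge given by (1) for $w,z'$ is not incident with $p_1$, so $w,z'$ have a common neighbour $u$ in $P[3,k-1]$. Then $w\not\sim y$, since otherwise $z'\dd p_1\dd y\dd w\dd u\dd z'$ is a $5$-hole. Let $p_i$ be the first neighbour of $w$ in $P^*$. Then $i$ is even: this follows from (2) if $w\not\sim p_0$, and otherwise $P[0,i]$ is a $w$-gap. So $y\dd p_1\cc p_i\dd w$ has odd length at most $k$, while $y\dd p_1\dd z'\dd u\dd w$ has length four. Neither path contains a common neighbour of $y,w$. This contradicts Corollary~\ref{sameparity}, and proves (3).

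\medskip
Statements (2) and (3) also hold with $P$ reversed. They give
\begin{equation}
\text{a vertex of $Y$ that is nonadjacent to $p_0$ or to $p_k$ is anticomplete to $Z$.}\tag{$*$}
\end{equation}
This proves the first assertion of the theorem. For the second, by (3) we may assume that every vertex of $Y$ adjacent to $p_1$ is adjacent to $p_0$, and likewise for $p_{k-1},p_k$. Then (1) and (2) give the following.

\claim{4}{If $y\in Y$ and $z\in Z$ are nonadjacent, then $E(y)\cap E(z)\ne\emptyset$. For every vertex of $Y\cup Z$, its first neighbour in $P$ has even index and its last has odd index.}

Call two nonadjacent vertices of $Y\cup Z$ \emph{compatible} if all links between them are even.

\claim{5}{Nonadjacent $w,w'\in Y\cup Z$ with $E(w)\cap E(w')\ne\emptyset$ are compatible. Conversely, if $T\subseteq Y\cup Z$ is a nonempty set of pairwise compatible vertices, then $\bigcap_{w\in T}E(w)\ne\emptyset$, and the first vertex of $P$ complete to $T$ has even index.}

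An odd link between $w,w'$ contains no common neighbour of $w,w'$. So one end of an edge in $E(w)\cap E(w')$ is anticomplete to the interior of the link. With the link it forms an odd hole, contrary to (A).

For the converse, let $\emptyset\ne T'\subseteq T$, and list the vertices of $P$ that have a neighbour in $T'$. By (4), the first has even index and the last has odd index. The subpath between two consecutive listed vertices is an edge of some $E(w)$ with $w\in T'$, or a $w$-gap with $w\in T'$, or the interior of a link between two members of $T'$. It is odd only in the first case. Thus $|\bigcup_{w\in T'}E(w)|$ is odd. By inclusion--exclusion,
\[
\Big|\bigcap_{w\in T}E(w)\Big|\equiv\sum_{\emptyset\ne T'\subseteq T}\Big|\bigcup_{w\in T'}E(w)\Big|\equiv2^{|T|}-1\equiv1\pmod2 .
\]
Let $p_i$ be the first vertex complete to $T$, and repeat the count using only the edges of $P[0,i]$. Now every union has the parity of $i$, and the intersection is empty. So $i$ is even. This proves (5).

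\claim{6}{If $y,y'\in Y$ are nonadjacent and have a common nonneighbour $z\in Z$, then they are compatible.}

Suppose $R$ is an odd link between them. By (4), a link containing $p_0$ or $p_k$ is even. So $R^*\subseteq P^*$ and $\len R\le k$. If $y,y'$ have a common neighbour $u\in P^*$, then $u\notin R^*$, so $\len R<k$; and $R$ and $y\dd u\dd y'$ contradict Corollary~\ref{sameparity}. So they have none.

By (4), choose $e\in E(y)\cap E(z)$ and $e'\in E(y')\cap E(z)$. These edges have no common end. Since $k\ge5$, there are nonadjacent $u,u'\in P^*$ that are ends of $e,e'$ respectively. Then $R$ and $y\dd u\dd z\dd u'\dd y'$ contradict Corollary~\ref{sameparity}. This proves (6).

\medskip
Call $T\subseteq Y\cup Z$ \emph{admissible} if it is stable and contains a nonneighbour of $p_0$.

\claim{7}{The vertices of an admissible set $T$ are pairwise compatible.}

Let $y_0\in T$ be nonadjacent to $p_0$. Then $y_0\in Y$, and $y_0$ is anticomplete to $Z$ by $(*)$. So (4), (5) and (6) show that $E(y_0)\cap E(w)\ne\emptyset$ for every other $w\in T$.

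Suppose there is an odd link between $w,w'\in T$. By (4), (5) and (6), either both are in $Z$, or both are in $Y$ and have no common nonneighbour in $Z$. In the second case each has a neighbour in $Z$. So in both cases $w,w'$ are adjacent to $p_0$ and $p_k$, by $(*)$. The link does not form an odd hole with $p_0$ or with $p_k$, so its interior is $P^*$. Thus one of $w,w'$, say $w$, has exactly the neighbours $p_0,p_1,p_k$ in $P$. Then $E(w)=\{p_0p_1\}$ is disjoint from $E(y_0)$, a contradiction. This proves (7).

\medskip
For admissible $T$, let $f(T)$ be the index of the first vertex of $P$ complete to $T$. By (5) and (7), it exists, it is even, and $2\le f(T)\le k-1$.

\claim{8}{Let $X\subseteq Y\cup Z$, and let $T$ maximize $f(T)$ among the admissible subsets of $X$. Then every $w\in X$ that is not complete to $T$ is adjacent to $p_{f(T)}$.}

Let $i=f(T)$ and suppose $w\not\sim p_i$. Then $w\notin T$, and $w$ has a nonneighbour $t_0\in T$. The set $T'=\{w\}\cup(T\setminus N(w))$ is stable. Suppose that $p_j$ is complete to $T'$ for some $j\le i-2$. Some $t\in T$ is nonadjacent to $p_j$, and necessarily $t\sim w$. Then $t_0\dd p_i\dd t\dd w\dd p_j\dd t_0$ is a $5$-hole. So there is no such $j$. In particular $p_0$ is not complete to $T'$, so $T'$ is admissible. Since $f(T')$ is even and different from $i$, it follows that $f(T')>i$, a contradiction. This proves (8).

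\medskip
By hypothesis there is an admissible set. Choose one, $T$, with $i=f(T)$ maximum, and let $y_0\in T$ be nonadjacent to $p_0$. We show that $p_i$ is complete to $Y\cup Z$. It is complete to $Z$ by $(*)$ and (8).

Suppose $w\in Y$ is nonadjacent to $p_i$. By (8), $w$ is complete to $T$. Let $z\in Z$ be nonadjacent to $w$. Since $z\dd p_i\dd y_0\dd w\dd p_0\dd z$ is not a $5$-hole, $w\not\sim p_0$. So $w$ is anticomplete to $Z$ by $(*)$, and therefore $T\subseteq Y$.

Apply (8) to $X=Z\cup\{w\}$, all of whose admissible subsets contain $w$. We obtain a vertex $p_j$ complete to $Z\cup\{w\}$, where $j$ is even, and $j\le i$ by the choice of $T$. As $w\not\sim p_i$, we have $j\le i-2$. So some $t\in T$ is nonadjacent to $p_j$. Since $t\in Y$, it has a nonneighbour $z'\in Z$. But then $z'\dd p_i\dd t\dd w\dd p_j\dd z'$ is a $5$-hole, a contradiction.
\end{proof}

We can now describe the cleaning. The following definitions make sense in any graph. A \emph{guess} is a triple $(x,c,h)$ of vertices with $x\sim c$ and $h\notin N[x]$. It determines three sets, computable in time $O(n^2)$:
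\begin{itemize}
\item $F$ is the vertex set of the component containing $h$ in the subgraph induced on $\{h\}\cup(V(G)\setminus N[\{x,c\}])$;
\item $S=N(F)\setminus N[c]$;
\item $K$ is obtained from $V(G)\setminus N[F]$ by removing all neighbours of $c$ that are complete to $S$.
\end{itemize}
Note that $F$ is always connected and anticomplete to $K\cup\{x\}$.

\begin{lemma}\label{guess}
There is a guess $(x,c,h)$ with $c\in V(P)$ such that $(F,P,x)$ is a frame, $P^*\subseteq K$, and no vertex of $K$ is adjacent to both $p_0$ and $p_k$.
\end{lemma}

\begin{proof}
We use the following observation. If $F$ is a base of $P$, and $w\in N(F)\setminus Y(F)$ has a nonneighbour in $Z(F)$, then $w$ is anticomplete to $P^*$, so $F\cup\{w\}$ is also a base of $P$.

\emph{Case 1: $Y(F)\subseteq N(p_0)$ for every base $F$ of $P$.}
Choose a base $F$ that is maximal subject to containing exactly one neighbour $h$ of $p_0$. One exists, because the interior of a path from $p_0$ to $p_k$ through any base is a base. Let $c=p_0$ and $x\in Z(F)$. By the observation and maximality, $S=N(F)\setminus N[c]$ is complete to $Z(F)$. Hence $N(F)\subseteq N[\{x,c\}]$, and $F$ is the set determined by the guess $(x,c,h)$. All of $Z(F)$ is removed in forming $K$. The only neighbour of $c$ in $P^*$ is $p_1$, and it is nonadjacent to $p_k\in S$. So $P^*\subseteq K$.

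\emph{Case 2: for some base $F_0$ of $P$, some $y\in Y(F_0)$ is nonadjacent to $p_0$.}
Let $F\supseteq F_0$ be a maximal base. Since $y$ has a neighbour in $P^*$, it is not in $F$, so $y\in N(F)$. By Theorem~\ref{structure}, $y$ is anticomplete to $Z(F_0)\supseteq Z(F)$, so $y\in Y(F)$. By the same theorem, some $c=p_i\in P^*$ is complete to $Y(F)\cup Z(F)$.

Let $x\in Z(F)$ and $h\in F$. Again the observation shows that $S=N(F)\setminus N[c]$ is complete to $Z(F)$. So $F$ is the set determined by $(x,c,h)$, and all of $Z(F)$ is removed in forming $K$. If $i<k/2$, then $k-i\ge3$, so $p_k$ belongs to $S$ and is nonadjacent to $p_{i-1},p_{i+1}$. If $i>k/2$, the same holds for $p_0$. So $P^*\subseteq K$.
\end{proof}

\section{Shortcuts}\label{sec:short}

Even after cleaning, a long subpath of $P$ need not be a shortest path. We show that when this goes wrong, there is an odd hole of a simple form.

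Say that two disjoint paths $a_1\cc a_r$ and $b_1\cc b_s$ form a \emph{ladder} if there are no edges $a_ib_j$ and $a_{i'}b_{j'}$ with $i<i'$ and $j>j'$. Draw the paths on parallel lines and the edges between them as segments. This is an outerplanar drawing, so each hole bounds a face. Hence every hole in a ladder consists of a subpath of each of the two paths.

\begin{lemma}\label{shortcut}
Let $F$ be a base of $P$. Let $K\supseteq P^*$ be disjoint from $N[F]$ and from $N(p_0)\cap N(p_k)$. Let $0\le a<b\le k$, and let $Q$ be a path from $p_a$ to $p_b$ with $Q^*\subseteq K$ and $\len Q\le b-a$. Then either
\begin{itemize}
\item[(i)] $P[0,a]\cup Q\cup P[b,k]$ is a path of length $k$, or
\item[(ii)] the vertex set of some odd hole is the disjoint union of a subpath of $Q^*$ with at least three vertices and a subpath of $P[a,b]$ with at least five vertices.
\end{itemize}
\end{lemma}

\begin{proof}
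Every odd path from $p_0$ to $p_k$ with interior in $K$ is the path of a frame, so it has length at least $k$.

\claim{1}{The neighbours in $P$ of any $w\in K$ lie in a three-vertex subpath of $P$.}

Otherwise $w\notin V(P)$, and its first and last neighbours $p_i,p_j$ satisfy $3\le j-i<k$. If $j-i$ is even, then $p_0\cc p_i\dd w\dd p_j\cc p_k$ is a shorter odd path. If $j-i$ is odd, then $P[i,j]$ is the path of a shorter frame, with hub $w$ and base $F\cup(V(P)\setminus V(P[i,j]))$. This proves (1).

\medskip
Write $Q=z_0\cc z_t$ with $z_0=p_a$, and assume that (i) is false. Then $t\ge2$. A \emph{cell} is a pair consisting of a subpath of $Q^*$ (its $Q$-part) and a disjoint subpath of $P$ (its $P$-part), whose vertices together induce a hole. The cell is \emph{odd} if the hole is. An odd cell has at least $k+4$ vertices, while $P$ has $k+1$ and $Q^*$ has at most $k-1$. So its $Q$-part has at least three vertices, and its $P$-part has at least five.

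\claim{2}{There is an odd cell.}

A \emph{shortcut} is a tuple $(s,s',\alpha,\beta)$ such that $0<s\le s'<t$, $z_s\sim p_\alpha$, $z_{s'}\sim p_\beta$, and $\beta-\alpha>s'-s+2$. If $t<b-a$, then $(1,t-1,a,b)$ is a shortcut. If $t=b-a$, then since (i) is false, some $z_i\in Q^*$ has a neighbour $p_\gamma$ with $\gamma>b$ or $\gamma<a$. (This includes the case when $z_i$ lies on $P$ outside $P[a,b]$, since then $z_i\in P^*$.) Then $(1,i,a,\gamma)$ or $(i,t-1,\gamma,b)$ is a shortcut.

Choose a shortcut with $s'-s$ minimum and then with $\beta-\alpha$ maximum. Write $R=r_1\cc r_q$ for $z_s\cc z_{s'}$. Then $\beta\ge\alpha+q+2$, and $q\ge2$ by (1). If $r_i\sim p_\gamma$, then the minimality of $s'-s$ gives
\begin{equation}
\gamma\le\alpha+i+1\ \text{ if }i<q,\qquad\qquad
\gamma\ge\beta-(q-i+2)\ge\alpha+i\ \text{ if }i>1.\tag{$\dagger$}
\end{equation}
Together with the maximality of $\beta-\alpha$, this gives $\alpha\le\gamma\le\beta$. Moreover $\gamma=\alpha$ only if $i=1$, and $\gamma=\beta$ only if $i=q$.

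No $r_i$ lies on $P$. For $1<i<q$, its two neighbours in $P$ would violate $(\dagger)$. If $r_1$ lay on $P$ it would equal $p_{\alpha+1}$, and $r_2$ would violate $(\dagger)$. If $r_q$ lay on $P$ it would equal $p_{\beta-1}$, and $r_{q-1}$ would violate $(\dagger)$.

So $p_0\cc p_\alpha\dd r_1\cc r_q\dd p_\beta\cc p_k$ is a path. It is shorter than $P$, and therefore even. By Corollary~\ref{sameparity}, $V(P)\cup V(R)$ contains an odd hole. By $(\dagger)$, $R$ and $P$ form a ladder, so this hole gives an odd cell. This proves (2).

\medskip
Choose an odd cell whose $P$-part is as short as possible, and from now on let $P[\alpha,\beta]$ denote its $P$-part.

\claim{3}{Neither $a$ nor $b$ lies strictly between $\alpha$ and $\beta$.}

By symmetry it suffices to treat $b$. Suppose that $z_t=p_b$ is an interior vertex of $P[\alpha,\beta]$. Among the odd cells with $P$-part $P[\alpha,\beta]$, choose one whose $Q$-part $z_s\cc z_{s'}$ (where $s<s'$) has $s'$ maximum. The argument below is symmetric in the two ends of $P[\alpha,\beta]$, so we may assume $z_s\sim p_\alpha$ and $z_{s'}\sim p_\beta$.

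The vertex $z_{t-1}$ has a neighbour in $P[\alpha,\beta-1]$, and $z_{s'}$ does not. Let $i>s'$ be least such that $z_i$ has a neighbour there; so $i<t$. Let $p_\gamma$ be its neighbour there with least index. None of $z_{s'+1},\dots,z_i$ lies in $P[\alpha,\beta-1]$, since its predecessor in $Q$ would have a neighbour there. None of them equals $p_\beta$ either. For otherwise $p_\beta=z_{s'+1}$, and moving this vertex to the $Q$-part gives an odd cell with a shorter $P$-part.

The paths $z_s\cc z_i$ and $P[\alpha,\gamma]$ form a cell. Its $P$-part is shorter than $P[\alpha,\beta]$, so it is even. Hence the paths
\[
Q_1=z_{s'}\dd p_\beta\dd p_{\beta-1}\cc p_\gamma\qquad\text{and}\qquad Q_2=z_{s'}\dd z_{s'+1}\cc z_i\dd p_\gamma
\]
have different parity. Each of them forms a hole with the path $D=z_{s'}\dd z_{s'-1}\cc z_s\dd p_\alpha\cc p_\gamma$.

Let $X=V(Q_1)\cup V(Q_2)$. Every edge between $z_{s'}\cc z_i$ and $p_\beta\cc p_\gamma$ is incident with $p_\beta$ or $z_i$, so these two paths form a ladder. An odd hole in $G[X]$ would therefore give an odd cell. Its $P$-part would have to be $P[\alpha,\beta]$, and its $Q$-part would end after $z_{s'}$, contrary to the choice of $s'$. So $G[X]$ has no odd hole.

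Let $Q'$ and $w$ be the path and vertex given by Lemma~\ref{parity}. The first and last neighbours of $w$ on $Q'$ are at odd distance at least $k$, and $G[X]$ has no odd hole. So an odd number of edges of $Q'$ have both ends adjacent to $w$. By (P) applied to $Q'\cup D$, the vertex $w$ has at least four neighbours in $Q'$. Only $p_\beta$ and $z_i$ can have degree at least four in $G[X]$.

If $w=p_\beta$, then $Q'=Q_2$, whose length is $i-s'+1<k$, a contradiction. If $w=z_i$, then $Q'=Q_1$, and by (1) the neighbours of $w$ in $Q_1$ are $z_{s'},p_{\gamma+2},p_{\gamma+1},p_\gamma$. These span an odd number of edges, so $\gamma+2=\beta$. Then $\len{Q_1}=3<k$, again a contradiction. This proves (3).

\medskip
By (3), $P[\alpha,\beta]$ is contained in $P[0,a]$, $P[a,b]$ or $P[b,k]$. In the first and last cases the cell has at most $(k-(b-a)+1)+(t-1)\le k$ vertices, contrary to (A). So (ii) holds.
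\end{proof}

\section{The algorithm}\label{sec:alg}

We no longer assume (A). Let $c$ be a vertex and let $K,L$ be disjoint vertex sets. The \emph{search} $(c,K,L)$ is a breadth-first search from $c$ in $G[\{c\}\cup K\cup L]$ in which only $c$ and the vertices of $K$ are expanded. It produces a tree $\mathcal T$ rooted at $c$. For each of its vertices $v$, the tree path from $c$ to $v$ is shortest among the paths from $c$ to $v$ with interior in $K$; in particular it is induced. Also:
\begin{equation}
\text{if $u$ has a child, $v\in V(\mathcal T)$ and $u\sim v$, then }\operatorname{depth}(v)\le\operatorname{depth}(u)+1.\tag{$\ddagger$}
\end{equation}

A path of $\mathcal T$ is \emph{vertical} if one end is an ancestor of the other. Consider sequences
\[
(u_0,\dots,u_i;\,v_j,\dots,v_0)\qquad(i,j\ge0)
\]
of vertices of $\mathcal T$ in which $u_{r+1}$ is the parent of $u_r$, $v_{r+1}$ is the parent of $v_r$, and $u_i\sim v_j$. Such a sequence is determined by its \emph{ends} $(u_0,v_0)$ and its \emph{top} $(u_i,v_j)$. It is an \emph{arch} if its vertices, in order, form a path of $G$. It is a \emph{ring} if $i,j\ge1$ and its vertices, in order, form a hole of $G$.

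\begin{lemma}\label{arches}
In time $O(n^2)$ one can perform a search and list all its arches and rings, each given by its ends, top and length.
\end{lemma}

\begin{proof}
First, there are at most five arches with given ends. If two of them had parameters $i\le i'$ and $j\le j'$, then the top of the first would be a chord of the second. So at most one has $i=0$, at most one has $j=0$, and all have different values of $i-j$. When $i,j\ge1$, the depths of $u_i,v_j$ differ by at most one by $(\ddagger)$, which leaves three possible values of $i-j$.

The arches with $i=j=0$ are the edges. Vertical paths are induced. So a sequence with $i+j\ge1$ is an arch if and only if
\begin{itemize}
\item $u_0,v_0$ are distinct and nonadjacent;
\item if $i\ge1$, deleting $u_0$ leaves an arch; and
\item if $j\ge1$, deleting $v_0$ leaves an arch.
\end{itemize}
A sequence with $i,j\ge1$ is a ring if and only if $u_0\sim v_0$ and both deletions leave arches. Process the pairs $(u_0,v_0)$ in increasing order of the sum of their depths. For each pair, it suffices to inspect the at most ten arches stored for the pairs obtained by replacing $u_0$ or $v_0$ by its parent. With an adjacency matrix this takes constant time.
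\end{proof}

The algorithm is as follows. It stops as soon as it obtains an odd hole.

\begin{description}
\item[Step 1.] Look for a pyramid by Lemma~\ref{pyramid}. Then look for a $5$-hole, by trying every edge with every three further vertices. Then look for a jewel by Theorem~\ref{jewel}. Each of these yields an odd hole.

\item[Step 2.] For every edge $uv$ and every $c\notin N[\{u,v\}]$, run the search $(c,K,L)$ with $K=V(G)\setminus N[\{u,v\}]$ and $L=N(\{u,v\})$. If some even arch has one end in $N(u)\setminus N[v]$ and the other in $N(v)\setminus N[u]$, then it forms an odd hole with $u,v$.

\item[Step 3.] For every guess $(x,c,h)$, compute $F$ and $K$ as in Section~\ref{sec:clean}, put $L=N(F)\cap N(x)$, and run the search $(c,K,L)$. An odd ring is an odd hole. An odd arch of length at least three, with ends in $L$ and interior in $K$, is the path of a frame with base $F$ and hub $x$, and so yields an odd hole.

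\item[Step 4.] If no odd hole has been obtained, report that there is none.
\end{description}

\begin{proof}[Proof of Theorem~\ref{main}]
Every interior vertex of an arch has a child, so it lies in $K\cup\{c\}$. The root $c$ is an interior vertex exactly when it belongs to the top and is not an end. So the conditions in Steps~2 and~3 can be checked in constant time per arch or ring. Each of these steps runs $O(mn)$ searches, and so takes time $O(mn^3)$ by Lemma~\ref{arches}. Step~1 takes time $O(mn^3\log^2n)$.

Every hole that is output is an odd hole of $G$. Conversely, suppose that $G$ has an odd hole and that Step~1 finds nothing. Then $G$ is reduced. Let $\ell\ge7$ be the length of a shortest odd hole.

\medskip
\emph{Case 1: $G$ has no frame of length at most $\ell-4$.}
We claim that for every shortest odd hole $C$ and every edge $uv$ of $C$, every $C$-major vertex $x$ is adjacent to $u$ or $v$. Suppose not. Let $D$ be the minimal subpath of $C$ that contains $uv$ and has both ends adjacent to $x$, and let $P$ be the other path of $C$ between these ends. Then $\len D\ge3$. Also $\len P\ge3$, because $P$ contains all the neighbours of $x$ in $C$. The hole formed by $D$ and $x$ is shorter than $C$, so $D$ is even. Thus $(D^*,P,x)$ is a frame of length at most $\ell-4$, a contradiction.

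Let $s\dd u\dd v\dd s'$ be a path of a shortest odd hole $C$, and let $c$ be the vertex of $C$ opposite the edge $uv$. Consider the search of Step~2 for $uv$ and $c$, and let $G'=G[K\cup\{s,u,v,s'\}]$. By the claim, every shortest odd hole of $G'$ containing $s\dd u\dd v\dd s'$ is clean in $G'$.

The path of $C$ from $c$ to $s$ that avoids $u$ has length $(\ell-3)/2\ge2$. By Theorem~\ref{geodesic}, it is a shortest path of $G'$. The tree path from $c$ to $s$ lies in $G'$ and is no longer. By the same theorem, substituting the tree path gives another shortest odd hole of $G'$, which is again clean. In this hole we can likewise substitute the tree path from $c$ to $s'$. So the two tree paths form an arch from $s$ to $s'$ of even length $\ell-3$, and Step~2 succeeds.

\medskip
\emph{Case 2: $G$ has a frame of length at most $\ell-4$.}
Then (A) holds. Consider the search of Step~3 for the guess $(x,c,h)$ given by Lemma~\ref{guess}, and let $\mathcal T$ be its tree. We have $p_0,p_k\in L$, and there is a path of length $k$ from $p_0$ to $p_k$ that contains $c$ and has interior in $K$. Every such path is the path of a frame with base $F$ and hub $x$. Among these paths, choose $P=p_0\cc p_k$ so that its maximal subpath that contains $c$ and lies in $\mathcal T$ is as long as possible. If $P$ lies in $\mathcal T$, then it is an arch, and Step~3 succeeds.

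Otherwise let $c=p_a$. Reversing $P$ if necessary, there is $b>a$ such that $P[a,b-1]$ lies in $\mathcal T$ and the edge $p_{b-1}p_b$ does not. The search reaches $p_b$. Let $Q$ be the tree path from $c$ to $p_b$. Then $Q^*\subseteq K$ and $\len Q\le b-a$, so Lemma~\ref{shortcut} applies. Its first outcome contradicts the choice of $P$. So some odd hole consists of a subpath of $Q^*$ with at least three vertices and a subpath of $P[a,b]$ with at least five.

If the second subpath contains $p_b$, then the neighbour of $p_b$ in the first subpath is its parent, because $Q$ is induced. In that case move $p_b$ to the first subpath. The hole is now the union of two disjoint vertical paths, each of length at least two, and two edges joining their ends. If the upper end of each path were adjacent to the lower end of the other, then by $(\ddagger)$ their lengths would sum to at most two. So the two upper ends are adjacent, and so are the two lower ends. Hence the hole is an odd ring, and Step~3 succeeds.
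\end{proof}

Only the pyramid test takes more than $O(mn^3)$ time. So on graphs known to contain no pyramid, the algorithm runs in time $O(mn^3)$.

\end{document}
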